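# The law of large numbers for excited random walks, and the planar zero–one law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an excited random walk in an i.i.d. uniformly elliptic cookie environment on $\mathbb Z^d$ has a deterministic limiting velocity for every $d\ge2$. For $d=2$ we prove the zero–one law for transience in every direction. Nothing is assumed about the number of cookies or their drifts.

## 1. Introduction

Let $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$. A *cookie environment* assigns a probability vector $\omega(x,\cdot,i)$ on $\mathcal E$ to each $x\in\mathbb Z^d$ and $i\ge1$. The *excited random walk* $X$ starts at $0$ and, on its $i$-th visit to $x$, steps to $x+e$ with probability $\omega(x,e,i)$. Throughout we make the standard assumptions of [KZ]:

- **(IID)** The stacks $\omega(x,\cdot,\cdot)$, $x\in\mathbb Z^d$, are i.i.d.
- **(UEL)** There is $\kappa>0$ with $\omega(x,e,i)\ge\kappa$ for all $x,e,i$.

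Let $P$ be the law averaged over $\omega$. For a nonzero linear functional $\ell$, put $A_\ell=\{\ell(X_n)\to+\infty\}$. We identify vectors with functionals.

**Theorem 1.** For every $d\ge2$ there is a deterministic $v\in\mathbb R^d$ such that $X_n/n\to v$ almost surely.

**Theorem 2.** If $d=2$, then $P(A_\ell)\in\{0,1\}$ for every $\ell$.

**Theorem 3.** Let $d\ge3$. Suppose that for some $e\in\mathcal E$, with positive probability,
$$X_n\cdot e\to\infty\quad\text{and}\quad\limsup_n\frac{\#\{X_0,\dots,X_n\}}{X_n\cdot e}<\infty .$$
Then $P(A_e)=1$, and $P(A_\ell)\in\{0,1\}$ for every $\ell$.

Theorem 3 applies whenever $v\neq0$. We do not prove the unconditional zero–one law for $d\ge3$.

### Previous results

For $d\ge2$, Kosygina and Zerner [KZ, §§3–4] give the weaker law $P(A_\ell\cup A_{-\ell})\in\{0,1\}$, and directional speeds on $A_\ell$ and on $A_{-\ell}$ separately. They ask for the zero–one law for $A_\ell$ itself. Amir, Berger and Orenshtein [ABO] proved it, and hence the law of large numbers, for $d=1$. For $d\ge2$, to my knowledge, both statements were known only for special classes, notably under drift conditions [BW, Z2, BR, MPRV].

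Another special class is random walk in random environment (RWRE), where $\omega(x,e,i)$ does not depend on $i$. For RWRE:

- The planar results follow from [SZ, ZM, Z1].
- Berger [Be] showed that there is at most one nonzero velocity when $d\ge5$.
- Preprints of OpenAI [O] from 2026 prove the zero–one law for $d\ge3$, which yields a deterministic velocity.
- Holmes and Salisbury [HS] obtain a deterministic velocity for two-valued environments without ellipticity.

The zero–one proofs in [ZM, O] use the quenched Markov property at a site where two opposite paths meet. Excited walks have no such property. We use none of these results, so Theorem 1 also gives an independent proof for uniformly elliptic RWRE.

### Method

Our setup resembles Roitershtein's treatment of RWRE on a strip [R]. He pushes an entrance law through a long product of layer-to-layer exit matrices, which describes a walker arriving from the far past. He also uses renewals at which the transverse coordinate is prescribed.

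We regard $\mathbb Z^d$ as a strip with infinite cross-section and push counting measure through its layers. We then glue pairs of opposite crossings at prescribed transverse offsets. Where [R] uses contraction of the exit matrices, we use moment estimates.

Loop erasure shows that the weights of these double crossings are summable over their heights (§3). If escape in both directions is possible, we show that they are not summable. This is done in §4 for $d\ge3$, under the range condition, and in §5 for $d=2$.

## 2. Stacks, blocks and loop erasure

Given $\omega$, sample independent arrows $\xi(x,i)\in\mathcal E$ with laws $\omega(x,\cdot,i)$. Under $P$ the arrow stacks $\xi(x,\cdot)$ are i.i.d. Given the arrows above it, each arrow takes each value with probability at least $\kappa$.

Let $X^x$ be the walk from $x$ that follows $\xi(y,i)$ on its $i$-th departure from $y$. All these walks read the same original stacks, and we take $X=X^0$.

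For a finite path $\gamma=(\gamma_0,\dots,\gamma_t)$, write $\gamma_{\rm end}=\gamma_t$ and $\operatorname{Dep}\gamma=\{\gamma_0,\dots,\gamma_{t-1}\}$. Let $[\gamma]$ be the event that $X^{\gamma_0}$ begins with $\gamma$, and call $w(\gamma)=P([\gamma])$ the *weight* of $\gamma$. The event $[\gamma]$ depends only on the stacks in $\operatorname{Dep}\gamma$. Weights therefore multiply under concatenation of paths with disjoint departure sets.

By ellipticity, exit times from slabs have exponential tails. Also, a walk that visits a slab infinitely often goes arbitrarily far on both sides of it. Thus, almost surely,
$$A_\ell\text{ holds, or }A_{-\ell}\text{ holds, or }\ \limsup\ell(X_n)=-\liminf\ell(X_n)=\infty.\tag{1}$$

Normalize $\ell$ by $\max_{e\in\mathcal E}\ell(e)=1$. Put $D_\ell=\{\ell(X_n)\ge0\ \forall n\}$ and $p_\ell=P(D_\ell)$.

A *bridge* is a path with $t\ge1$ and $\ell(\gamma_0)\le\ell(\gamma_i)<\ell(\gamma_t)$ for all $i<t$. Its *height* is $H=\ell(\gamma_t-\gamma_0)$. A *block* is a bridge that is not a concatenation of two bridges. Every bridge factors uniquely into blocks, and these have disjoint departure sets.

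The next lemma is the regeneration structure of Sznitman and Zerner [SZ]; see also [KZ] and [O, §2].

**Lemma 4.** We have $p_\ell>0$ if and only if $P(A_\ell)>0$. In that case:

(a) The weight $w$ is a probability measure on blocks from $0$, and $EH<\infty$. Given $D_\ell$, the walk is a concatenation of i.i.d. blocks with law $w$.

(b) Any property that holds almost surely given $D_\ell$ holds, almost surely on $\{\sup\ell(X_n)=\infty\}$, for some shifted path $(X_{t+n}-X_t)_{n\ge0}$. In particular $\{\sup\ell(X_n)=\infty\}=A_\ell$ almost surely.

(c) If also $p_{-\ell}=0$, then $P(A_\ell)=1$.

*Proof.* By (1), $D_\ell\subset A_\ell$ almost surely. Conversely, suppose $P(A_\ell,\ \inf\ell(X_n)\ge-m)>0$ for an integer $m$. Let $\alpha$ be the straight path from $-me$ to $0$, where $\ell(e)=1$. Keeping the probability positive, fix the finite lists of arrows that the walk uses in $\operatorname{Dep}\alpha$. The resulting event is a cylinder event for these stacks intersected with an event for the other stacks. Put an extra arrow $e$ on top of each list. The new event has positive probability, and on it $X^{-me}$ follows $\alpha$ and then the old trajectory. Hence $p_\ell>0$.

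(a) Consider the event that $X$ begins with given blocks $\beta_1,\dots,\beta_k$ and never afterwards goes below their endpoint. Its probability is $p_\ell\prod w(\beta_i)$. For fixed $k$ these events are disjoint subsets of $D_\ell$, so $F=\sum_\beta w(\beta)\le1$.

The total weight of bridges from $0$ of height at most $r$ is the expected number of strict records of height at most $r$ made before entering $\{\ell<0\}$. This is at least $p_\ell\lfloor r\rfloor$. Hence $\sum_kF^k=\infty$, so $F=1$ and the events above exhaust $D_\ell$. The elementary renewal theorem gives $EH\le1/p_\ell$.

(b) At a strict record, the half-space ahead is unused. So for any path event $B$, the shifted path lies in $B\cap D_\ell$ with conditional probability $P(B\cap D_\ell)$. After each failure of $D_\ell$, try again at the next strict record. On $\{\sup\ell(X_n)=\infty\}$ some trial succeeds almost surely.

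(c) This follows from (1) and (b). ∎

The next lemma replaces the Markov property. It is the cycle-popping argument of Wilson [W]; see also [DF].

**Lemma 5.** Suppose $[\gamma]$ occurs, and let $\lambda$ be the chronological loop erasure of $\gamma$. Let $V$ contain $\gamma_{\rm end}$ and be disjoint from $\operatorname{Dep}\gamma$. Suppose $X^x$ first reaches $V$ at a site $x'\ne\gamma_{\rm end}$.

Remove the arrows used by $\gamma$. In the remaining stacks, the walk from $x$ still first reaches $V$ at $x'$. Up to that time it avoids $\lambda$ and visits only sites that $X^x$ visited on its way to $x'$.

*Proof.* *Popping* a directed cycle of top arrows means deleting those arrows. A walk that meets such a cycle for the first time goes once around it, and afterwards sees the popped stacks. So popping deletes at most this one loop from each trajectory.

Erasing the loops of $\gamma$ in order amounts to popping finitely many cycles in $\operatorname{Dep}\gamma$. After this, the top arrows along $\lambda$ lead to $\gamma_{\rm end}$. The cycles avoid $V$, so in the popped stacks the walk from $x$ still first reaches $V$ at $x'$, along a subsequence of its old path.

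If it met $\lambda$ on the way, it would follow $\lambda$ and reach $V$ at $\gamma_{\rm end}$. So it avoids $\lambda$, and removing the arrows of $\lambda$ as well does not affect it. ∎

## 3. Double crossings

Write $x=(x_1,\bar x)$ with $\bar x\in\mathbb Z^{d-1}$, and call $x_1$ the *level* of $x$. Put $p_\pm=p_{\pm e_1}$. The total weight $u_n$ of $e_1$-bridges of height $n$ from $0$ is the probability of reaching level $n$ before level $-1$. It is nonincreasing in $n$ and lies in $[p_+,1]$.

A *double crossing* of the slab $\{0\le x_1<n\}$ is a pair $(\gamma,\delta)$, where $\gamma$ is an $e_1$-bridge from level $0$ to level $n$ and $\delta$ is a $(-e_1)$-bridge from level $n-1$ to level $-1$. We identify pairs that differ by a common translation.

The *top offset* is $\bar\delta_0-\bar\gamma_{\rm end}$, and the *bottom offset* is $\bar\delta_{\rm end}-\bar\gamma_0$. Define
$$Q_n(y,y')=\sum P([\gamma]\cap[\delta]),$$
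summed over double crossings of height $n$ with top offset $y$ and bottom offset $y'$.

Each row sum $Q_n\mathbf 1(y)$ is at most $1$. Double crossings with matching offsets can be stacked, and disjoint slabs are independent. Hence
$$Q_{n+m}\ge Q_nQ_m.\tag{2}$$

**Lemma 6.** For every $y$, $\ \sum_{n\ge1}Q_n\mathbf 1(y)\le\kappa^{-|y|_1-1}$.

*Proof.* The number $Q_n\mathbf 1(y)$ is the probability that $X$ crosses the slab upward along some $\gamma$, and that $X^x$ leaves it downward, where $x=(n-1,\bar\gamma_{\rm end}+y)$. This event depends only on the stacks in the slab.

Given those stacks, with probability at least $\kappa^{|y|_1+1}$ the walk $X$ continues along a shortest path in level $n$ and then steps down to $x$. By Lemma 5, with $V$ the complement of the slab, it then leaves the slab downward. So its maximal level before it reaches level $-1$ is exactly $n$. These events are disjoint for different $n$. ∎

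## 4. Dimensions $d\ge3$

In this section bridges and blocks refer to the direction $e_1$, and $\beta$ is a random block.

**Proposition 7.** If $d\ge3$, $p_+>0$ and $E|\operatorname{Dep}\beta|<\infty$, then $p_-=0$.

Assume these hypotheses and suppose, for a contradiction, that $q:=p_+p_-/2>0$.

### 4.1 Moment estimates

For a function $g$ on $\mathbb Z^d$, put
$$\|g\|_*=\sum_k\|g(k,\cdot)\|_{4/3}.$$
Convolution with a subprobability measure does not increase this norm.

Let $U_k(y)$ be the total weight of bridges from $0$ to $(k,y)$. Let $S,S'$ be independent random walks from $0$ whose steps have the law of $\beta_{\rm end}$, so that $U_k(y)=P(S\text{ hits }(k,y))$. Let $\rho_k$ be the probability that $S$ and $S'$ have no common point on levels $1,\dots,k$. For integers $r\ge0$ let
$$\varepsilon_r=E\big[|\operatorname{Dep}\beta|;\ |\operatorname{Dep}\beta|>r\big],$$
so $\varepsilon_r\to0$. Define the nondecreasing functions
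$$\chi(h)=\sum_{1\le k\le h}\|U_k\|_{4/3},\qquad \sigma(h)=\min_{r\ge0}\Big(2\varepsilon_0\varepsilon_rh+(4r)^{d-1}\sum_{0\le k<h}\rho_k\Big).$$

**Lemma 8.** We have $\chi(h)=O(h^{3/4})$ and $\sigma(h)=O(h)$. At least one of these bounds holds with $o$ in place of $O$.

*Proof.* Taking $r=0$ gives the bound on $\sigma$.

Call a block *simple* if it consists of one transverse step followed by the step $e_1$. Among the first $j$ blocks, condition on which are simple and on all the other blocks. The level of $S_j$ is then fixed. Its transverse part is a translate of a sum of $N$ i.i.d. steps charging all transverse unit vectors, where $N$ is binomial with mean proportional to $j$.

Since $d-1\ge2$, the atoms of this sum are at most $C/(1+N)$. Its law thus has $\ell^{4/3}$ norm at most $C(1+N)^{-1/4}$. Hence $\|P(S_j=\cdot)\|_*\le Cj^{-1/4}$. Summing over $j\le h$ bounds $\chi$.

The common points of $S$ and $S'$ form a possibly terminating renewal sequence. Their expected number, excluding $0$, is $\sum_k\|U_k\|_2^2$. If this sum is infinite, then $\rho_k\to0$, so $\sigma(h)=o(h)$. If it is finite, use $\|U_k\|_{4/3}\le\|U_k\|_2^{1/2}$ and Hölder's inequality to get
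$$\sum_{k_0<k\le h}\|U_k\|_{4/3}\le h^{3/4}\Big(\sum_{k>k_0}\|U_k\|_2^2\Big)^{1/4}.$$
Thus $\chi(h)=o(h^{3/4})$. ∎

**Lemma 9.** For each integer $h\ge1$ and real $b\ge1$ there is a translation-invariant family $\mathcal B(h,b)$ of bridges of height $h$ with the following properties.

(a) The bridges of height $h$ from $0$ outside the family have total weight at most $3/b$.

(b) Let $Z=\sum c(\gamma)1_{[\gamma]}$, summed over the members that start on a fixed level, with deterministic $0\le c(\gamma)\le1/s$. Suppose $\mu=EZ<\infty$, and put $\tau=b^2\sigma(h)/s$. Then, with an absolute constant $C$,
$$EZ^2\le\mu(\mu+\tau),\qquad E(Z-\mu)_+^4\le C(\mu^2\tau^2+\mu\tau^3).$$

*Proof.* Call a site of a path *$r$-far* if its sup-distance from the path's first point on the same level is at least $r$. An $r$-far departure site of a bridge lies in a block with more than $r$ departure sites. Sum over the starting level of that block and use $u_j\le1$. This gives, for all $k$ and $r$,
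$$\sum_\gamma w(\gamma)\,\#\{r\text{-far sites of }\operatorname{Dep}\gamma\text{ on level }k\}\le\varepsilon_r,\tag{3}$$
where $\gamma$ ranges over bridges of height $h$ from $0$. For $r=0$ every site is counted.

*Construction.* Fix $r$ attaining the minimum in $\sigma(h)$. Let $\mathcal B'$ consist of the bridges of height $h$ with at most $b\varepsilon_0h$ departure sites, at most $b\varepsilon_rh$ of which are $r$-far. By (3) and Markov's inequality, this discards weight at most $2/b$.

Let $\mathcal X$ be the set of sites $X_t$ for which $(X_0,\dots,X_t)$ is a proper initial segment of a member of $\mathcal B'$. It obeys the same two bounds. For a set $A$ of sites define
$$\operatorname{cap}(A)=\sum_{u:\,u_1=0}P\big((\mathcal X+u)\cap A\ne\emptyset\big).$$
This is subadditive in $A$. We claim that
$$\sum_\gamma w(\gamma)\operatorname{cap}(\operatorname{Dep}\gamma)\le b\,\sigma(h).\tag{4}$$

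The left side counts the distinct differences $x'-x$ with $x\in\mathcal X$ and $x'\in\operatorname{Dep}\gamma$ on the same level, where $X$ and $\gamma$ are weighted independently. By (3), pairs in which $x$ or $x'$ is $r$-far contribute at most $2b\varepsilon_0\varepsilon_rh$.

Every other difference is at distance less than $2r$ from some $d_k$, where $d_k$ is the difference between the two paths' first points on level $k$. Suppose $d_k\notin\{d_0,\dots,d_{k-1}\}$. Then the two initial bridges of height $k$, translated to have the same endpoint, share no other block boundary point. Reversing the order of their blocks shows that such pairs have total weight at most $\rho_k$. So these differences contribute at most $(4r)^{d-1}\sum_{k<h}\rho_k$, which proves (4).

Let $\mathcal B(h,b)$ consist of the translates of those $\gamma\in\mathcal B'$ from $0$ with $\operatorname{cap}(\operatorname{Dep}\gamma)\le b^2\sigma(h)$. Then (a) follows from (4).

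*Moments.* We may assume that the fixed level is $0$. Condition on $[\gamma^1]\cap\dots\cap[\gamma^j]$ for members $\gamma^i$ of the family, and put $A=\bigcup_i\operatorname{Dep}\gamma^i$. The terms of $Z$ with $\operatorname{Dep}\gamma\cap A=\emptyset$ are independent of the conditioning. They contribute at most $\mu$ to the conditional mean.

For each starting point $u$, at most one bridge of height $h$ occurs. If it is in the family and meets $A$, then $X^u$ up to its first visit to $A$ is a proper initial segment of a member of $\mathcal B'$. The latter event depends only on the stacks outside $A$. So the remaining terms contribute at most $\operatorname{cap}(A)/s\le j\tau$. By induction,
$$EZ^j\le\mu(\mu+\tau)\cdots(\mu+(j-1)\tau).$$

If $\mu\le\tau$, this gives $EZ^4\le24\mu\tau^3$. If $\mu>\tau$, take $t=1/(2\sqrt{\mu\tau})$. Then
$$Ee^{t(Z-\mu)}\le e^{-t\mu}(1-t\tau)^{-\mu/\tau}\le e^{t^2\mu\tau}=e^{1/4},$$
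so $E(Z-\mu)_+^4\le C\mu^2\tau^2$. ∎

### 4.2 Survival and spreading

Call a probability measure $\nu$ on $\mathbb Z^{d-1}$ *$s$-spread* if all its atoms are at most $1/s$.

**Lemma 10 (survival).** Fix $K\ge1$. For all large $s$, every $s$-spread $\nu$ and every $1\le n\le Ks$ satisfy $\nu Q_n\mathbf 1\ge q$.

*Proof.* Place the slab at $\{-n<x_1\le0\}$ and let the downward crossing start at $0$. Take $b=12/p_+$ and set
$$M=\sum_\gamma\nu(-\bar\gamma_{\rm end})1_{[\gamma]},$$
summed over the members of $\mathcal B(n,b)$ that cross this slab. On $D=D_{-e_1}$ the walk $X$ almost surely crosses the slab downward. Hence $\nu Q_n\mathbf 1\ge E[M;D]$. By Lemmas 8 and 9,
$$\tfrac34p_+\le EM\le1,\qquad EM^2\le1+CK.$$

Given $\varepsilon>0$, choose an event $G$ determined by the stacks in a finite set $V$, with $P(G\triangle D)\le\varepsilon$. By (3), bridges departing from some site of $V$ contribute at most $|V|\varepsilon_0/s$ to $EM$. Every other term is independent of $G$. By Cauchy–Schwarz,
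$$E[M;D]\ge(p_--\varepsilon)\Big(\tfrac34p_+-\frac{|V|\varepsilon_0}{s}\Big)-\sqrt{\varepsilon(1+CK)}.$$
Choose $\varepsilon$ small and then $s$ large. ∎

The downward crossing may depend strongly on the upward one. The next proof therefore takes a supremum over all its possible endpoints, and controls that supremum by chaining.

**Lemma 11 (spreading).** Fix $L\ge1$ and $\eta>0$. There is $K\ge1$ such that, for all large $s$, every $s$-spread $\nu$ and every $\Lambda\subset\mathbb Z^{d-1}$ with $|\Lambda|\le Ls$ satisfy
$$\nu Q_{n}(\Lambda)\le\eta,\qquad\text{where } n=\lfloor Ks\rfloor.$$

*Proof.* Use the slab $\{0\le x_1<n\}$. If $X^x$ begins with a bridge $\gamma$ ending on level $n$, put $f(x)=\nu(-\bar\gamma_{\rm end})$. Otherwise put $f(x)=0$. Then $0\le f\le1/s$, and
$$E\|f(k,\cdot)\|_1=u_{n-k}\le1\qquad(k<n).\tag{5}$$
For any function $F$ on $\mathbb Z^d$ write $F^\Lambda(x)=\sum_{y\in\Lambda}F(x-(0,y))$. Starting the downward crossing at $(n-1,0)$, we see that
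$$\nu Q_n(\Lambda)\le E\sup_{z:\,z_1=0}f^\Lambda(z).\tag{6}$$

*Step 1: cutting bridges at several scales.* Let $b,A\ge1$ be constants to be chosen. Define $I$ by $As/2<2^I\le As$. For $0\le i\le I$ put
$$m_i=2^i,\qquad b_i=b\,2^{(I-i)/100}.$$
Take $K=4bA$, so that $\sum_ib_im_i<n$ for large $s$.

Define a random kernel $\mathbf G_i$ as follows. Put $\mathbf G_i(x,x')=1/m_i$ if $X^x$ begins with a bridge to $x'$ that has at most $m_i$ blocks, has height $h\le b_im_i$, and belongs to $\mathcal B(h,b_i^2)$. Otherwise put $\mathbf G_i(x,x')=0$.

The mean $G_i=E\mathbf G_i$ is a translation-invariant subprobability kernel. Markov's inequality, Lemma 9(a) and Lemma 8 give
$$G_i\mathbf 1\ge1-\frac{EH+3}{b_i},\qquad \|G_i(0,\cdot)\|_*\le\frac{\chi(b_im_i)}{m_i}\le Cb_im_i^{-1/4}.\tag{7}$$

Set $f_{I+1}=f$ and $f_i=\mathbf G_if_{i+1}$. Each $f_i(x)$ depends only on the stacks on levels $\ge x_1$.

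We have $0\le f_i\le f$. Indeed, if $\mathbf G_i(x,x')f(x')>0$, then $x'$ ends one of the first $m_i$ blocks of the bridge from $x$ to level $n$, and $f(x')=f(x)$. Hence $\mathbf G_if\le f$.

Let $g_i=(G_0\cdots G_{i-1})(0,\cdot)$, with $g_0$ the point mass at $0$. Disjoint slabs are independent and $u$ is nonincreasing, so
$$E\|f_0(0,\cdot)\|_1=\sum_xg_{I+1}(x)\,u_{n-x_1}\ge u_n\|g_{I+1}\|_1.$$
By (5) and (7), $E\|(f-f_0)(0,\cdot)\|_1\le C/b$. So replacing $f$ by $f_0$ in (6) costs at most $C/b$.

*Step 2: telescoping.* Put $F_i=(\mathbf G_i-G_i)f_{i+1}$. Then
$$f_0^\Lambda(z)=\sum_xg_{I+1}(x)f^\Lambda(z+x)+\sum_{i=0}^I\sum_xg_i(x)F_i^\Lambda(z+x).$$
Hölder's inequality on each level gives
$$E\sup_{z_1=0}f_0^\Lambda(z)\le\|g_{I+1}\|_*\sup_kE\|f^\Lambda(k,\cdot)\|_4+\sum_{i=0}^I\|g_i\|_*\sup_kE\|(F_i^\Lambda)_+(k,\cdot)\|_4.\tag{8}$$
We have $\|f^\Lambda(k,\cdot)\|_4\le|\Lambda|^{1/4}\|f(k,\cdot)\|_1$. By (5) and (7), the first term in (8) is therefore at most $Cb(L/A)^{1/4}$.

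Choose $b$ and then $A$ so that this bound plus the cost from Step 1 is at most $\eta/2$. It remains to show that the sum in (8) tends to $0$ as $s\to\infty$, uniformly in $\nu$ and $\Lambda$. Below, $C'$ may depend on $L,b,A$.

*Step 3: fluctuations.* For $x$ on level $k$, split according to the height of the bridge:
$$F_i^\Lambda(x)=\frac1{m_i}\sum_{h\le b_im_i}(Z_{x,h}-\mu_{x,h}),\qquad Z_{x,h}=\sum_\gamma f_{i+1}(\gamma_{\rm end})1_{[\gamma]}.$$
Here $\gamma$ ranges over members of $\mathcal B(h,b_i^2)$ that have at most $m_i$ blocks and start in $x-(\{0\}\times\Lambda)$. The quantity $\mu_{x,h}$ is the conditional mean of $Z_{x,h}$ given the stacks on levels $\ge k+h$.

Under this conditioning Lemma 9(b) applies, with $\tau$ at most
$$\tau_i=b_i^4\sigma(b_im_i)/s\le Cb_i^5m_i/s\le C'.$$
Moreover $\mu_{x,h}\le L$, and $E\sum_{x:\,x_1=k}\mu_{x,h}\le Ls$ by (5). Hence
$$E\sum_{x:\,x_1=k}(Z_{x,h}-\mu_{x,h})_+^4\le C's\tau_i^2.$$
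By the triangle inequality over $h$, the $i$-th term of the sum in (8) is at most
$$C'\|g_i\|_*\,b_i(s\tau_i^2)^{1/4}=C'b_i^3\,\|g_i\|_*\,\sigma(b_im_i)^{1/2}s^{-1/4}.\tag{9}$$

We have $\|g_0\|_*=1$, and $\|g_i\|_*\le\chi(b_{i-1}m_{i-1})/m_{i-1}$ for $i\ge1$. The $O$-bounds of Lemma 8 thus bound (9) by
$$C'b_i^5(m_i/s)^{1/4}\le C'2^{-(I-i)/5}.$$
When $I-i$ is fixed, $b_i$ is constant and $m_i\asymp s$, so the $o$-bound of Lemma 8 makes (9) tend to $0$. By dominated convergence the sum tends to $0$. ∎

*Proof of Proposition 7.* Apply Lemma 11 with $L=8/q^2$ and $\eta=q/2$, and then Lemma 10 with the resulting $K$. Let $\nu$ be $s$-spread with $s$ large, and let $n=\lfloor Ks\rfloor$.

The set $\Lambda=\{y:\nu Q_n(y)>1/(Ls)\}$ has at most $Ls$ points, so $\nu Q_n(\Lambda^c)\ge q/2$. Normalizing the restriction to $\Lambda^c$ gives
$$\nu Q_n\ge(q/2)\,\nu',\qquad\text{where }\nu'\text{ is }(4s/q)\text{-spread}.$$

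Start from the uniform measure $\nu_0$ on a large set of $s_0$ points, and iterate. By (2), there are heights $N_j$ with $\nu_0Q_{N_j}\ge(q/2)^j\nu_j$, where $\nu_j$ is $s_j$-spread and $s_j=(4/q)^js_0$. By (2) and Lemma 10,
$$\sum_n\nu_0Q_n\mathbf 1\ge\sum_{1\le n\le s_j}\nu_0Q_{N_j+n}\mathbf 1\ge q\,(q/2)^j\lfloor s_j\rfloor.$$
The right side tends to infinity with $j$, contradicting Lemma 6. ∎

## 5. The plane

Let $d=2$ and $p_\ell>0$. By a lattice symmetry we may take $\ell(x)=x_1+\alpha x_2$ with $0\le\alpha\le1$. For a random block $\beta$ define
$$\varphi_\theta(x)=x_2-\theta\ell(x),\qquad\Delta_\theta=\varphi_\theta(\beta_{\rm end}),\qquad R_\theta=\max_i|\varphi_\theta(\beta_i)|.$$
In this section $h$ ranges over powers of $2$.

**Proposition 12.** There is $\theta$ with $ER_\theta<\infty$ and $E\Delta_\theta=0$. There are also numbers $s_h$ with $s_{2h}/s_h\to\sqrt2$ such that, for i.i.d. blocks:

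- the process $t\mapsto s_h^{-1}\sum_{i\le th}\Delta_\theta^{(i)}$ converges in law to standard Brownian motion;
- for each $t$, $\ s_h^{-1}\max_{i\le th}R^{(i)}_\theta\to0$ in probability.

*Proof.* On $\{H\le h\}$ the duration of a block has exponential tails. So we may define $\theta_h$ by $E[\Delta_{\theta_h};H\le h]=0$, and put
$$s_h=\big(hE[\Delta_{\theta_h}^2;H\le h]\big)^{1/2},\qquad r_h=\big(hE[R_{\theta_h}^4;H\le h]\big)^{1/4},\qquad a_h=s_h+r_h.$$
The single step $e_1$ is a block. So is the step $e_2$ if $\alpha>0$, and the pair of steps $e_2,e_1$ if $\alpha=0$. These blocks give
$$s_h\ge c\sqrt h\,(1+|\theta_h|).\tag{10}$$
Also $hP(H>h)\to0$, because $EH<\infty$.

*Step 1: walls.* Write $\varphi=\varphi_{\theta_h}$ and $m=4EH+2$. Fix an integer $N$ with $N\,EH>m+1$, and consider $Nh$ i.i.d. blocks. With probability tending to $1$, each has height at most $h$ and their total height exceeds $mh+1$.

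Apply Kolmogorov's inequality to the variables $\Delta_{\theta_h}1_{H\le h}$, and Markov's inequality to $R_{\theta_h}^41_{H\le h}$. For a suitable constant $C_1$ and large $h$, with probability at least $1/2$ the concatenated path has the two properties above and stays in $\{|\varphi|\le C_1a_h\}$.

By (10) we can choose an integer $W$ with $4(C_1a_h+|\theta_h|)\le W\le C_2a_h$. For $j\in\mathbb Z$, let $z_j$ be the site with second coordinate $jW$ and $\ell(z_j)\in[-1,0)$. Say there is a *wall at $j$* if $X^{z_j}$ reaches $\{\ell>mh\}$ without leaving the band $\{|\varphi-jW|\le W/4\}$. The bands are disjoint, so these events are independent. By Lemma 4(a), each has probability at least $p_\ell/2$.

Suppose there is a wall at some $j\ge1$. We claim that $X$ cannot reach a site $x'$ with $\varphi(x')>(j+1)W$ while staying in $\Sigma=\{0\le\ell\le mh\}$.

Suppose it does. Let $\gamma$ be $X^{z_j}$ stopped on reaching $\{\ell>mh\}$. Lemma 5, with $V=\{\gamma_{\rm end},x'\}$, gives a lattice path in $\Sigma$ from $0$ to $x'$ that avoids the loop erasure of $\gamma$. But this loop erasure crosses $\Sigma$ from bottom to top inside the band, and so separates $0$ from $x'$ in $\Sigma$. This is a contradiction.

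The same argument applies for $j\le-1$. Therefore, for large $h$ and all $t>0$,
$$P\big(X\text{ reaches }\{|\varphi|>ta_h/2\}\text{ before leaving }\Sigma\big)\le Ce^{-ct}.\tag{11}$$

*Step 2: wide blocks.* For $t\ge1$, call a block *wide* if $R_{\theta_h}>ta_h$ and $H\le2h$. Let $\pi$ be the probability of this. For large $h$ we have $\pi\le1/h+P(H>h)\le1/2$.

Given $D_\ell$, one of the first $h$ blocks is wide with probability at least $\frac12\min(1,h\pi)$. Given the index of the first wide block, the earlier blocks have expected total height at most $2hEH$. With conditional probability at least $1/2$, their total height is at most $4hEH$, and then the event in (11) occurs.

Hence $\min(1,h\pi)\le Ce^{-ct}$, so $h\pi\le Ce^{-ct}$ for all $t$ above a fixed constant. Together with $hP(H>h)\to0$, dominated convergence gives
$$hE[R_{\theta_h}^k;\ h<H\le2h]=o(a_h^k),\qquad k=1,2,4.\tag{12}$$

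*Step 3: a recursion.* By (12),
$$\theta_{2h}-\theta_h=\frac{E[\Delta_{\theta_h};h<H\le2h]}{E[H;H\le2h]}=o(a_h/h).$$
Changing $\theta$ by $\varepsilon$ changes $\Delta_\theta$ and $R_\theta$ by at most $|\varepsilon|H$. Also $E[H^k;H\le2h]=O(h^{k-1})$. So (12) and Minkowski's inequality give
$$s_{2h}=\sqrt2\,s_h+o(a_h),\qquad r_{2h}=2^{1/4}r_h+o(a_h).$$
Thus $x_h=s_h/a_h$ satisfies
$$x_{2h}=\psi(x_h)+o(1),\qquad\psi(x)=\frac{\sqrt2\,x}{\sqrt2\,x+2^{1/4}(1-x)}.$$
The map $\psi$ is continuous and increasing, with $\psi(x)>x$ on $(0,1)$. Hence $x_h\to0$ or $x_h\to1$. The first alternative gives $a_{2h}/a_h\to2^{1/4}$, contradicting (10). So $r_h=o(s_h)$ and $s_{2h}/s_h\to\sqrt2$.

Consequently $a_h/h$ decays geometrically along powers of $2$. So $\theta_h$ converges to some $\theta$, with $\theta-\theta_h=o(s_h/h)$. Summing (12) with $k=1$ shows $ER_\theta<\infty$. Furthermore,
$$hE[\Delta_\theta;H\le h]=o(s_h),\qquad hE[\Delta_\theta^2;H\le h]\sim s_h^2,\qquad hE[R_\theta^4;H\le h]=o(s_h^4).$$
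The first relation gives $E\Delta_\theta=0$. Since $hP(H>h)\to0$, the remaining claims follow from Markov's inequality and the functional central limit theorem for triangular arrays under Lyapunov's condition. ∎

*Proof of Theorem 2.* By Lemma 4, it suffices to rule out $p_\ell\,p_{-\ell}>0$. Suppose this holds.

*Reduction to a coordinate direction* (compare [Si, O]). By Proposition 12, blocks have integrable diameter. So by Lemma 4(b), whenever $p_{\ell'}>0$, the direction $X_n/|X_n|$ converges on $A_{\ell'}$ to a deterministic unit vector, namely the direction of the mean block displacement.

Let $v_\pm$ be these vectors for $\pm\ell$. They are distinct, since $\pm\ell(v_\pm)>0$. If $v_-\ne-v_+$, then $\ell'=v_++v_-$ is positive on both. Then $A_{\ell'}$ contains both $A_\ell$ and $A_{-\ell}$, and carries two limiting directions, which is impossible. So $v_-=-v_+$.

After a lattice symmetry we have $v_+\cdot e_1>0$. Then $p_+p_->0$, and the limiting directions on $A_{\pm e_1}$ are $\pm v_+$. Hence Proposition 12 holds for both $e_1$ and $-e_1$ with the same functional $\varphi(x)=x_2-\theta x_1$, the one that vanishes at $v_+$. Denote the two scales by $s_h^\pm$ and the two block heights by $H^\pm$.

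*Two independent paths* (this arrangement is also used in [Be, O]). Stack i.i.d. upward blocks one below another, forming a path $\Gamma^+$ that ends at $0$. Independently, concatenate i.i.d. downward blocks into a path $\Gamma^-$ starting at $(-1,y)$.

The depths that are partial sums of heights in both sequences form a renewal process. Its renewal probabilities are at least $p_+p_-$, so its gaps have finite mean $\bar n$. These depths cut the pair of paths into *pieces*, which are i.i.d. up to translation of each path. The offset $Y_j$ after $j$ pieces is a random walk with $Y_0=y$.

Let $\zeta$ be the number of consecutive initial pieces in which, on every level, all departure sites of $\Gamma^-$ have larger second coordinate than all departure sites of $\Gamma^+$. If $\gamma$ and $\delta$ have disjoint departure sets, then $w(\gamma)w(\delta)=P([\gamma]\cap[\delta])$. So Lemma 6 gives
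$$E_y\zeta\le\sum_nQ_n\mathbf 1(y)<\infty.\tag{13}$$

The increment $Y_j-Y_0$ is the sum of the $\varphi$-displacements of all blocks in the first $j$ pieces. These pieces contain $(1+o(1))j\bar n/EH^\pm$ blocks of $\Gamma^\pm$. Put
$$\varsigma_h^2=\bar n\Big(\frac{(s_h^+)^2}{EH^+}+\frac{(s_h^-)^2}{EH^-}\Big),$$
so that $\varsigma_{2h}/\varsigma_h\to\sqrt2$. By Proposition 12 and independence, $(Y_{\lfloor th\rfloor}-Y_0)/\varsigma_h$ converges to standard Brownian motion.

The largest number of blocks in any of the first $th$ pieces is $o(h)$. By Proposition 12 and continuity of the limit, the largest oscillation of $\varphi$ along either path within one of these pieces is $o(\varsigma_h)$ in probability.

Let $K$ be a power of $2$. By the reflection principle, Brownian motion from $1$ stays above $1/2$ until time $K$ and ends above $2\sqrt K$ with probability at least $2c_0/\sqrt K$, where $c_0>0$ is absolute. Hence there is $h_0$ such that, for all $h\ge h_0$ and $y\ge\varsigma_h$,
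$$P_y\big(\zeta\ge Kh,\ Y_{Kh}\ge\varsigma_{Kh}\big)\ge c_0/\sqrt K.$$
The bound is uniform in $y$ because the event is increasing in $y$.

Iterating gives $P_y(\zeta\ge K^jh_0)\ge(c_0/\sqrt K)^j$ for $y\ge\varsigma_{h_0}$. Choosing $K>c_0^{-2}$ yields $E_y\zeta=\infty$, contradicting (13). ∎

## 6. Proofs of Theorems 1 and 3

We need one more lemma. For RWRE it is due to Zerner [Z1].

**Lemma 13.** If $p_+=0$, then $\limsup_nX_n\cdot e_1/n\le0$ almost surely.

*Proof.* By Lemma 4 and (1), $\liminf X_n\cdot e_1=-\infty$ almost surely.

An *excursion* is a path from level $0$ stopped on first reaching level $-1$. A *history* $\mathfrak h$ is a finite list of excursions. Performed in order, they prescribe finitely many arrows. Condition on these arrows, remove them, and start a walk at a site $a$ on level $0$. Let $\zeta(\mathfrak h,a)$ be the time it takes to reach level $-1$.

This time is almost surely finite. Indeed, with positive probability $X^{-e_1}$ produces the history $\mathfrak h$ and then enters at $a$, by moving within level $-1$ between the excursions.

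For each $R$, the laws of $\zeta(\mathfrak h,a)$ over histories of total length at most $R$ are tight. If not, translate so that $a=0$ and choose $\mathfrak h_j$ with $P(\zeta(\mathfrak h_j,0)>j)\ge\varepsilon$. Pass to a subsequence along which the number and shapes of the excursions are constant, and each starting point is either constant or tends to infinity. Let $\mathfrak h$ be the list of the constant excursions. For every fixed $t$ and all large $j$,
$$P(\zeta(\mathfrak h,0)>t)=P(\zeta(\mathfrak h_j,0)>t)\ge\varepsilon,$$
which contradicts finiteness.

Let $T_k$ be the hitting time of level $k$, and fix an integer $B$. Applying tightness $B$ times gives an integer $R$ with the following property. Given the past at a finite $T_k$, with probability at least $1/2$ none of the first $B$ excursions into $\{x_1\ge k\}$ lasts $R$ or more steps.

Let $J_k$ be the event that $T_{k+R}<\infty$ and level $k$ is visited at most $B$ times before $T_{k+R}$. Its conditional probability at $T_k$ is at most $1/2$, and it is determined at $T_{k+R}$. By the strong law for bounded martingale differences along each residue class modulo $R$, the set of $k$ for which $J_k$ occurs has upper density at most $1/2$.

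Hence $\liminf T_k/k\ge B/2$ almost surely. Since $B$ is arbitrary, the lemma follows. ∎

*Proof of Theorem 1.* Fix $e\in\mathcal E$. If $p_e>0$, let $v_e$ be the mean height of a block divided by its mean duration, with $v_e=0$ when the mean duration is infinite. If $p_e=0$, let $v_e=0$. Lemma 4, the strong law and Lemma 13 give
$$\frac{(X_n\cdot e)_+}{n}\longrightarrow v_e1_{A_e}\quad\text{almost surely.}$$

Suppose $v_e>0$. Then blocks have finite mean duration, so $E|\operatorname{Dep}\beta|<\infty$. For $d\ge3$, Proposition 7 and Lemma 4(c) give $P(A_e)=1$. For $d=2$, Theorem 2 gives the same.

So in every case the limit is the constant $v_e$. Therefore $X_n/n\to\sum_{e\in\mathcal E}v_e\,e$ almost surely. ∎

*Proof of Theorem 3.* The hypothesis gives $p_e>0$. Blocks have disjoint departure sets and finite mean height. So the range condition and the strong law force $E|\operatorname{Dep}\beta|<\infty$. Proposition 7 and Lemma 4(c) give $P(A_e)=1$.

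Given $D_e$, each $A_\ell$ is a tail event of the i.i.d. blocks, so it has conditional probability $0$ or $1$. By Lemma 4(b), $P(A_\ell)$ has the same value. ∎
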